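\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rA}{\mathrm{A}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\Db}{\mathbf{D}^{\mathrm{b}}}
\newcommand{\coh}{\mathrm{coh}}
\newcommand{\cHom}{\mathcal{H}\!\mathit{om}}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
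\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{setup}[theorem]{Setup}

\title{Derived categories of Fano threefolds deform to curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the derived categories of smooth complex Fano threefolds up to deformation and exceptional objects.
For a threefold~$X$ in any of the $105$ families, the derived category of~$X$ and the derived category of a curve of genus~$h^{1,2}(X)$ can be joined by a chain of smooth and proper families of categories, once finitely many exceptional objects are adjoined to both.
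Thus the dimension of the intermediate Jacobian is a complete invariant, and every coincidence between such dimensions comes from a deformation of categories.
The main tool is a degeneration formula, valid in any dimension, in which the objects that absorb the singularities are created by gluing.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The periodic table}

Smooth complex Fano threefolds form $105$ deformation families~\cite{IP,MM}.
Besides~$\P^3$ and the quadric, those of Picard rank one are the del Pezzo threefolds~$\sY_d$ of degree~$d$ and the prime threefolds~$\sX_g$ of genus~$g$.
Their intermediate Jacobians have the following dimensions:
\begin{equation*}
\begin{array}{c|ccccc|cccccccccc}
 & \sY_1 & \sY_2 & \sY_3 & \sY_4 & \sY_5 & \sX_2 & \sX_3 & \sX_4 & \sX_5 & \sX_6 & \sX_7 & \sX_8 & \sX_9 & \sX_{10} & \sX_{12}\\
\hline
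h^{1,2} & 21 & 10 & 5 & 2 & 0 & 52 & 30 & 20 & 14 & 10 & 7 & 5 & 3 & 2 & 0
\end{array}
\end{equation*}
This list is known as Mukai's periodic table, and its repetitions call for an explanation.

Kuznetsov~\cite{K09} looked for one in derived categories.
The orthogonal complement of a suitable exceptional collection on a Fano threefold, now called a Kuznetsov component, retains the intermediate Jacobian.
He conjectured that the components of~$\sY_d$ and~$\sX_{2d+2}$ are equivalent for suitable pairs of threefolds, and proved this for~$d\ge3$.
For~$d=2$ the conjecture is false~\cite{SZ,BP}.
Kuznetsov and Shinder~\cite{KS25} then discovered that the right relation is \emph{deformation}.
They constructed smooth and proper families of categories in which the components of~$\sX_{2d+2}$ specialize to those of~$\sY_d$, or, for~$d=1$, to a resolution of the component of a nodal~$\sY_1$.

Their theorem treats five pairs of families.
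It leaves open which components of Fano threefolds are related by deformation in general, and whether any invariant besides~$h^{1,2}$ separates them.
In particular, one would like to know whether the components of irrational threefolds, which have the odd cohomology of a curve, are related to actual curves.

\subsection{The classification theorem}

A Kuznetsov component depends on the choice of an exceptional collection, so we ask these questions in a form that does not depend on this choice.

\begin{definition}
\label{def:stable}
Two smooth and proper categories are {\sf deformation equivalent} if they are joined by a finite chain in which any two neighbours are fibers of a smooth and proper category over a smooth connected curve.
An {\sf exceptional extension} of~$\cA$ is a smooth and proper category with a semiorthogonal decomposition~$\langle\cA,E_1,\dots,E_n\rangle$, where the objects~$E_i$ are exceptional.
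We write~$\approx$ for the equivalence relation generated by deformations and exceptional extensions.
\end{definition}

\begin{theorem}
\label{thm:main}
Let~$X$ be any smooth complex Fano threefold and let~$C$ be a smooth projective curve of genus~$h^{1,2}(X)$.
There are exceptional extensions
\begin{equation*}
\langle \Db(X),E_1,\dots,E_m\rangle
\qquad\text{and}\qquad
\langle \Db(C),E'_1,\dots,E'_n\rangle
\end{equation*}
which are deformation equivalent.
\end{theorem}

For instance, up to exceptional objects the derived categories of a cubic threefold, a quartic threefold, and a sextic double solid deform to those of curves of genus~$5$, $30$, and~$52$.
This happens although the intermediate Jacobian of a smooth cubic is never the Jacobian of a curve~\cite{CG}.

\begin{corollary}
\label{cor:classification}
Let~$X$ and~$X'$ be smooth complex Fano threefolds, and let~$\cA\subset\Db(X)$ and~$\cA'\subset\Db(X')$ be the orthogonals of any exceptional collections.
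Then~$\cA$ and~$\cA'$ have deformation equivalent exceptional extensions if and only if~$h^{1,2}(X)=h^{1,2}(X')$.
\end{corollary}

It also follows that additive deformation invariants of categories see only the Betti numbers of a Fano threefold.

\begin{corollary}
\label{cor:additive}
Let~$\nu$ be an invariant of smooth and proper categories with values in an abelian group, additive for semiorthogonal decompositions and constant in families.
If~$X$ is a smooth complex Fano threefold of Picard rank~$\rho$ with~$h^{1,2}(X)=g$, and~$E$ is an elliptic curve, then
\begin{equation*}
\nu(\Db(X)) = g\,\nu(\Db(E)) + (2+2\rho-2g)\,\nu(\Db(\mathrm{pt})).
\end{equation*}
\end{corollary}

\subsection{A sketch of the proof}

The degenerations in~\cite{KS25} have a single nonfactorial node.
We need degenerations whose central fiber has two components, and we handle them by the following formula.

\begin{theorem}[see Theorem~\ref{thm:degeneration}]
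\label{thm:intro-degeneration}
Let~$\cY\to B$ be a projective semistable degeneration, of any dimension, whose central fiber has two components~$Y_1$ and~$Y_2$.
Assume that~$Y_1\cap Y_2$ has a full exceptional collection of sheaves, each of which is the restriction of an object of~$\Db(Y_1)$.
Then a smooth fiber~$\cY_b$ satisfies
\begin{equation*}
\Db(\cY_b)\approx\Db(Y_1)\oplus\Db(Y_2).
\end{equation*}
\end{theorem}

The proof builds on categorical absorption~\cite{KS23}.
An object of the central fiber with $\Ext$-algebra~$\CC[\theta]$, $\deg\theta=2$, pushes forward to an exceptional object of the total space, and passing to its orthogonal removes part of the singularity.
Such objects need not exist.
For a reducible curve, Alexeev and Kuznetsov~\cite{AK} overcame this by first adjoining an exceptional object along the structure sheaf, and the case of curves in Theorem~\ref{thm:intro-degeneration} is essentially theirs.
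Our main addition is a general procedure (Proposition~\ref{prop:killing}) that kills unwanted self-extensions one at a time, at the cost of two exceptional objects each.
We carry a categorical resolution along to identify the limit.

We apply the formula to threefolds acquiring a cusp.
As for curves, the semistable reduction of a cusp has an elliptic tail, and so a cusp splits off an elliptic curve from the derived category.

To use this, we degenerate a hypersurface to one of the form~$\{a_1b_2=a_2b_1\}$ and pass to its small resolution.
This is the splitting construction familiar for Calabi--Yau threefolds~\cite{GH}.
It creates many nodes at once.
We impose them one at a time, trade each node but the last for a cusp, and find that the last one is nonfactorial.
So a splitting changes the derived category, up to~$\approx$, by a sum of elliptic curves.
At most three splittings turn each of the main irrational Fano families into the blowup of a curve or a quadric fibration.
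The remaining families reduce to these.
Finally, we move all the exceptional objects to the two ends of the resulting chain.

\subsection{Limits of the result}

Exceptional extensions cannot be avoided.
The Euler characteristic of Hochschild cohomology is constant in families.
It equals~$11$ for the Kuznetsov component of a cubic threefold~\cite[\S8]{K09b} and~$8$ for a curve of genus~$5$.
We do not bound the number of objects adjoined, so for the five pairs of~\cite{KS25} the theorem proved there is more precise than ours.
Our proof also uses the classification of Fano threefolds, and it leaves the following question open.

\begin{problem}
Does Theorem~\ref{thm:main} hold for every smooth projective rationally connected threefold with torsion free cohomology?
\end{problem}

\subsubsection*{Structure of the paper}
The geometry of splittings is described in~\S\ref{sec:splitting}.
We prove the degeneration formula in~\S\ref{sec:formula} and apply it to nodes and cusps in~\S\ref{sec:cusps}.
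In~\S\ref{sec:fano} we go through the Fano families, and in~\S\ref{sec:chains} we deduce Theorem~\ref{thm:main} and its corollaries.
Appendix~\ref{sec:appendix} contains two technical lemmas.

\subsubsection*{Conventions}
We work over~$\CC$.
Categories are idempotent complete pretriangulated dg categories, functors between them are derived, and~$\Fib=\Cone[-1]$.
In a decomposition~$\langle\cA,\cB\rangle$ there are no morphisms from~$\cB$ to~$\cA$.
By mutations, the position of the exceptional objects in Definition~\ref{def:stable} is irrelevant.
We denote by~$(B,o)$ a smooth connected affine pointed curve, which we shrink freely, by~$R$ its coordinate ring, and by~$t$ a generator of the ideal of~$o$.
An {\sf orbifold} is a smooth separated Deligne--Mumford quotient stack with quasiprojective coarse space.
We use the blowup and root stack formulas for orbifolds, and the smoothness of their derived categories, from~\cite{BLS,BSch}.

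\section{Splitting a hypersurface}
\label{sec:splitting}

In this section we break the passage from a hypersurface to its splitting into steps of two kinds.

\begin{definition}
Let~$\cX\to B$ be a flat projective family of threefolds with smooth total space, which is smooth outside one point~$p\in\cX_o$.
We call it a {\sf cuspidal degeneration} if~$\cX_o$ has a singularity of type~$\rA_2$ at~$p$.
In this case~$\Bl_p\cX_o$ is smooth and its exceptional divisor is a quadric cone.
We call it a {\sf nonfactorial degeneration} if~$p$ is a node and~$\cX_o$ has a projective small resolution~$\widehat X$ with a line bundle of degree~$1$ on the exceptional curve.
\end{definition}

\begin{setup}
\label{setup}
Let~$V$ be a smooth connected projective fourfold.
Let~$\alpha$ and~$\beta$ be base point free divisor classes, each defining a morphism birational onto its image.
We assume that the class~$M\coloneqq-K_V-\alpha-\beta$ is nef, that~$M^3(\alpha+\beta)>0$, and that~$n\coloneqq\alpha^2\beta^2\ge2$.
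Let~$X\in|\alpha+\beta|$ be a smooth hypersurface.
\end{setup}

For~$a_1,a_2\in\rH^0(\cO(\alpha))$ and~$b_1,b_2\in\rH^0(\cO(\beta))$ we put
\begin{equation*}
X(a,b)\coloneqq\{a_1b_2=a_2b_1\},\qquad Z(a,b)\coloneqq\{a_1=a_2=b_1=b_2=0\}.
\end{equation*}
For general~$(a,b)$ the scheme~$Z(a,b)$ consists of~$n$ reduced points, which are nodes of~$X(a,b)$, and the threefold
\begin{equation*}
X^{\mathrm s}\coloneqq\{u_1a_1+u_2a_2=u_1b_1+u_2b_2=0\}\subset\P^1\times V
\end{equation*}
is smooth.
We call it the {\sf splitting} of~$X$.
The projection~$X^{\mathrm s}\to X(a,b)$ is an isomorphism away from~$Z(a,b)$ and a small resolution of the nodes.
The bundle~$\cO_{\P^1}(1)$ has degree~$1$ on each exceptional curve.

\begin{lemma}
\label{lem:independent}
If~$Z=Z(a,b)$ is finite, the map~$\rH^0(\cO_V(\alpha+\beta))\to\rH^0(\cO_Z(\alpha+\beta))$ is surjective.
\end{lemma}

\begin{proof}
The Koszul resolution of~$I_Z(\alpha+\beta)$ has the terms
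\begin{align*}
F_1&=\cO(\alpha)^{\oplus2}\oplus\cO(\beta)^{\oplus2}, &
F_2&=\cO(\alpha-\beta)\oplus\cO^{\oplus4}\oplus\cO(\beta-\alpha),\\
F_3&=\cO(-\alpha)^{\oplus2}\oplus\cO(-\beta)^{\oplus2}, &
F_4&=\cO(-\alpha-\beta),
\end{align*}
and it is enough to check that~$\rH^j(F_j)=0$.
Each summand of~$F_1$ and~$F_2$ is the sum of~$K_V$ and a nef and big class, and each summand of~$F_3$ is the negative of a nef and big class.
So for~$j\le3$ the Kawamata--Viehweg theorem applies.
The space~$\rH^4(F_4)$ is dual to~$\rH^0(\cO(-M))$, which vanishes because~$M$ is nef and not numerically trivial.
\end{proof}

Next we let two of the nodes collide.

\begin{lemma}
\label{lem:collision}
There is a pair~$(a,b)$ such that the singular points of~$X(a,b)$ are~$n-2$ nodes and one point of type~$\rA_3$, and~$|\alpha+\beta|$ induces a versal deformation of all of them simultaneously.
\end{lemma}

\begin{proof}
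Let~$U\subset V$ be the open set where the morphisms given by~$\alpha$ and~$\beta$ are immersions.
Consider the triples~$(p,a,b)$ such that~$p\in U\cap Z(a,b)$, the differentials~$da_1,da_2,db_1$ are independent at~$p$, and~$db_2$ lies in their span.
The $1$-jets of the four sections at~$p$ can be prescribed arbitrarily.
Hence these triples form an irreducible variety, which dominates both the space of~$(a_1,a_2,b_1)$ and the space of~$(b_1,b_2)$.

Take a general triple.
Then the surfaces~$S_a=\{a_1=a_2=0\}$ and~$S_b=\{b_1=b_2=0\}$ are smooth.
The curve~$\Gamma=\{a_1=a_2=b_1=0\}$ is smooth and irreducible, $\beta$ maps it birationally onto a curve of degree~$n$, and~$b_2$ is a general tangent hyperplane.
Therefore~$Z=Z(a,b)$ consists of a double point at~$p$ and~$n-2$ reduced points~\cite[\S III.1]{ACGH}.

Now replace~$(b_1,b_2)$ by a general basis of their span.
This does not change~$Z$, and makes~$X(a,b)$ a general member of the linear system spanned by the products~$a_ib_j$.
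By Bertini's theorem it is smooth away from~$S_a\cup S_b$.
It is smooth along~$(S_a\cup S_b)\setminus Z$ because the two surfaces are smooth.
The reduced points of~$Z$ are nodes.

Trivialize the line bundles near~$p$.
Up to a scalar there is one combination~$g=\lambda_1a_1+\lambda_2a_2+\mu_1b_1+\mu_2b_2$ with~$dg(p)=0$.
Both~$\lambda$ and~$\mu$ are nonzero, since~$S_a$ and~$S_b$ are smooth, so for a general basis~$\lambda_1\mu_2\ne\lambda_2\mu_1$.
This means that~$g$ is not isotropic for the dual of the quadratic form~$a_1b_2-a_2b_1$.
After rescaling~$g$ we can thus write
\begin{equation*}
a_1b_2-a_2b_1=xy+z^2+g^2,
\end{equation*}
where~$x,y,z$ are combinations of the four sections with independent differentials at~$p$.
Complete them to local coordinates~$(x,y,z,w)$.
Since~$Z$ has length~$2$ at~$p$, the function~$g(0,0,0,w)$ vanishes to order exactly~$2$.
For the weights~$(2,2,2,1)$ the leading part of the equation is therefore~$xy+z^2+cw^4$ with~$c\ne0$, and~$p$ has type~$\rA_3$.

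The Tjurina scheme~$\tau$ of~$X(a,b)$ contains~$Z$, and~$I_Z/I_\tau$ has length~$1$.
The sheaf~$I_Z(\alpha+\beta)$ is globally generated, so its sections surject onto this quotient.
Together with Lemma~\ref{lem:independent} this shows that~$\rH^0(\cO_V(\alpha+\beta))$ surjects onto~$\rH^0(\cO_\tau(\alpha+\beta))$, which is the required versality.
\end{proof}

\begin{proposition}
\label{prop:ladder}
In Setup~\textup{\ref{setup}} there are smooth projective rationally connected threefolds~$W_0=X,W_1,\dots,W_{n-1}$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item
For~$0\le k\le n-2$ there is a cuspidal degeneration whose smooth fibers are deformations of~$W_k$, such that~$\Bl_p\cX_o$ is a deformation of~$W_{k+1}$.
\item
There is a nonfactorial degeneration whose smooth fibers are deformations of~$W_{n-1}$, such that~$\widehat X$ is the blowup of~$X^{\mathrm s}$ along~$n-1$ disjoint smooth rational curves.
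\end{enumerate}
\end{proposition}

\begin{proof}
Let~$\Sigma_k\subset|\alpha+\beta|\times V^k$ parameterize hypersurfaces with~$k$ distinct marked nodes, other singularities being allowed.
For general~$(a,b)$ the set~$Z(a,b)$ is a general hyperplane section of the image of the curve~$\Gamma$, so the monodromy acts on it as the full symmetric group~\cite[\S III.1]{ACGH}.
Hence the general hypersurfaces~$X(a,b)$, with all possible markings, form an irreducible subset of~$\Sigma_k$.
By Lemma~\ref{lem:independent} their nodes can be smoothed independently.
So this subset lies in the smooth locus of a single component~$\Sigma_k^\circ$, and a general member of~$\Sigma_k^\circ$ has no unmarked singularities.

Let~$W_k$ be the blowup of such a member at its nodes.
It is well defined up to deformation.
It is rationally connected by~\cite{QZ}, because the nodal hypersurface is terminal and its anticanonical class is the restriction of~$M$, which is nef and big.

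(i)
Let~$X_*$ be the hypersurface of Lemma~\ref{lem:collision} with~$k$ of its nodes marked.
This is a smooth point of~$\Sigma_k$ lying on~$\Sigma_k^\circ$, and the germ of~$\Sigma_k^\circ$ at~$X_*$ maps submersively to the miniversal deformation of~$\rA_3$.
Since~$\rA_3$ deforms to~$\rA_2$, this germ contains a hypersurface~$X_c$ whose only unmarked singularity is a cusp.
Take a smooth curve in~$\Sigma_k^\circ$ through~$X_c$ along which the value of the equation at the cusp has nonzero derivative.
Blowing up the~$k$ marked sections in the family over this curve gives a cuspidal degeneration of~$W_k$.

The discriminant of~$\rA_3$ is irreducible.
Hence the members of the germ with an unmarked singularity form an irreducible hypersurface.
It contains the partial smoothings of nearby general hypersurfaces~$X(a,b)$ that keep one of the two colliding nodes.
So its general member, with the extra node marked, belongs to~$\Sigma_{k+1}^\circ$.
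Deform~$X_c$ to such a member so that the cusp turns into a node, and blow up the~$k+1$ sections of double points.
The result is a smooth family joining~$\Bl_p\cX_o$ to~$W_{k+1}$.

(ii)
Mark~$n-1$ nodes of a general~$X(a,b)$, take a curve in~$\Sigma_{n-1}^\circ$ that smooths the last node to first order, and blow up the marked sections.
The central fiber has a small resolution obtained by blowing up~$n-1$ of the exceptional curves of~$X^{\mathrm s}$.
The bundle~$\cO_{\P^1}(1)$ has degree~$1$ on the remaining curve.
\end{proof}

\section{The degeneration formula}
\label{sec:formula}

\subsection{Models}

A {\sf model} is an $R$-linear category~$\cD$ that is proper over~$R$ and smooth over~$\CC$.
The basic example is~$\Db(\cY)$ for an orbifold~$\cY$ flat and proper over~$B$.
A semiorthogonal component of a model is a model.
Given~$P\in\cD$, we can {\sf adjoin} an object~$H$ with~$\REnd(H)=R$ {\sf along}~$P$, on the left or on the right:
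\begin{align*}
\langle H,\cD\rangle,&\qquad \RHom(H,G)=\RHom(P,G)\quad\text{for~$G\in\cD$},\\
\langle \cD,H\rangle,&\qquad \RHom(G,H)=\RHom(G,P)\quad\text{for~$G\in\cD$}.
\end{align*}
Both gluings are models by~\cite{LS}, since the smoothness of~$R$ makes the gluing bimodule perfect over~$\CC$.

We write~$\cD_b$ for the base change of~$\cD$ to a point~$b\in B$, and~$\cD_o^{\coh}\supset\cD_o$ for the category of $R/t$-modules in~$\cD$.
For~$\cD=\Db(\cY)$ the latter two categories are~$\Db(\cY_o)\supset\Perf(\cY_o)$.
The forgetful functor~$i_*\colon\cD_o^{\coh}\to\cD$ has a left adjoint~$i^*$, with values in~$\cD_o$, and a right adjoint~$i^!=i^*[-1]$.
Truncating the bimodule~$R/t\otimes_RR/t$ gives a functorial triangle
\begin{equation}
\label{eq:theta}
F[1]\longrightarrow i^*i_*F\longrightarrow F\xrightarrow{\ \theta\ }F[2],
\end{equation}
whose first two arrows are the adjunction morphisms.
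Consequently,
\begin{equation}
\label{eq:push}
\RHom(i_*F,i_*G)\cong\Cone\bigl(\theta\colon\RHom(F,G)[-2]\to\RHom(F,G)\bigr).
\end{equation}
The complexes~$\RHom(i_*F,P)$ and~$\RHom(P,i_*F)$ are finite dimensional for all~$P\in\cD$, since they are perfect over~$R$ and their cohomology is killed by~$t$.

Call~$F\in\cD_o^{\coh}$ {\sf nodal} if the spaces~$\Ext^j(F,F)$ are finite dimensional, vanish for~$j\ll0$, and for~$j\gg0$ have dimension~$1$ if~$j$ is even and~$0$ if~$j$ is odd.
Its {\sf defect} is the number
\begin{equation*}
\sum_{j\le2r}\dim\Ext^j(F,F)-(r+1),\qquad r\gg0.
\end{equation*}
By~\eqref{eq:push} the central element~$\theta$ acts bijectively in large degrees, so none of its powers is zero.
Hence the defect is nonnegative, and it vanishes exactly when~$\Ext^\bullet(F,F)=\CC[\theta]$.
In that case~$F$ is a $\P^{\infty,2}$-object in the sense of~\cite{KS23}, and~$i_*F$ is exceptional by~\eqref{eq:push}.

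\begin{proposition}
\label{prop:killing}
A nodal object~$F$ can be turned into a nodal object of defect zero by finitely many operations of the following form\textup: adjoin an object~$H$ to the model, and replace~$F$ by the cone or the fiber of a morphism between~$F$ and a shift of~$i^*H$.
\end{proposition}

\begin{proof}
Assume that the defect is positive.
We decrease it by one in two steps.
Shifts are omitted when homogeneous morphisms are composed.

If~$\theta$ acted injectively on~$\Ext^\bullet(F,F)$, this algebra would embed in its localization~$\CC[\theta^{\pm1}]$.
Being bounded below, it would equal~$\CC[\theta]$.
So~$\theta$ has a kernel, and by~\eqref{eq:push} there is a homogeneous class~$x\in\Ext^\bullet(i_*F,i_*F)$ that does not come from~$\Ext^\bullet(F,F)$.

{\bf Step 1.}
Adjoin~$H$ on the left along~$i_*F$.
The object~$i^*H$ is exceptional, and
\begin{equation*}
\RHom(F,i^*H)=0,\qquad\RHom(i^*H,F)=\REnd(i_*F).
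\end{equation*}
The identity of~$i_*F$ thus gives a triangle
\begin{equation*}
i^*H\longrightarrow F\xrightarrow{\ j\ }F'\xrightarrow{\ q\ }i^*H[1].
\end{equation*}
By semiorthogonality and~\eqref{eq:push},
\begin{equation*}
\REnd(F')\cong\Fib\bigl(\CC\oplus\REnd(F)\to\REnd(i_*F)\bigr)\cong\CC\oplus\REnd(F)[-2].
\end{equation*}
So~$F'$ is nodal with the same defect as~$F$.
The connecting map of this fiber sequence takes~$x$ to~$y\coloneqq j\circ x\circ q$, and~$y\ne0$ by the choice of~$x$.

{\bf Step 2.}
Let~$x'\colon H[e]\to i_*F'$ be the morphism adjoint to~$j\circ x$, where~$e$ is the appropriate shift, and put~$P\coloneqq\Cone(x')$.
Adjoin~$H'$ on the right along~$P$.
Let~$F''$ be the fiber of the morphism~$F'\to i^!H'$ that corresponds to the natural map~$i_*F'\to P$.
As before,
\begin{equation*}
\REnd(F'')\cong\CC\oplus\Phi,
\end{equation*}
where~$\Phi$ is the fiber of the composition~$\REnd(F')\to\REnd(i_*F')\to\RHom(i_*F',P)$.
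The octahedral axiom gives a triangle
\begin{equation*}
\REnd(F')[-2]\longrightarrow\Phi\longrightarrow\RHom(i_*F',H[e])\xrightarrow{\ \partial\ }\REnd(F')[-1].
\end{equation*}
The third term equals~$\RHom(F',i^*H[e-1])$, so it is one-dimensional and spanned by~$q$.
By~\eqref{eq:theta} the map~$\partial$ is composition with~$i^*x'$ followed by the counit~$i^*i_*F'\to F'$.
In other words, it is composition with~$j\circ x$.
Thus~$\partial(q)=\pm y\ne0$, and the cohomology of~$\Phi$ is~$(\Ext^\bullet(F',F')/\CC y)[-2]$.
It follows that~$F''$ is nodal and its defect is one less than that of~$F$.
\end{proof}

\subsection{Resolutions}

The following structure supplies nodal objects and keeps track of the central fiber.

\begin{definition}
\label{def:resolution}
A {\sf resolution of length~$m$} of a model~$\cD$ is a Verdier localization~$\pi\colon\cT\to\cD_o^{\coh}$ of a smooth and proper category~$\cT$ with the following properties.
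\begin{enumerate}[label=\textup{(R\arabic*)}]
\item
The kernel~$\cK$ of~$\pi$ is generated, as a thick subcategory, by objects~$K_1,\dots,K_m$ with~$\REnd(K_i)\cong\CC\oplus\CC[-3]$ and~$\RHom(K_i,K_j)=0$ for~$i>j$.
\item
There are objects~$L_1,\dots,L_m$ with~$\RHom(L_i,K_i)\cong\CC$ and~$\RHom(L_i,K_j)=0$ for~$i>j$.
\item
The Serre functor~$\bS$ of~$\cT$ takes~$\cK$ into~$\cK$.
\end{enumerate}
\end{definition}

If we adjoin~$H$ to~$\cD$, the category~$\cD_o^{\coh}$ is glued with the exceptional object~$i^*H$ along a module with finite dimensional values.
Gluing~$\cT$ along the pullback of this module gives an exceptional extension of~$\cT$.
Its new object is orthogonal to~$\cK$ on both sides.
Hence~$\pi$ extends to a localization with the same kernel, and the Serre functor does not change on~$\cK$.
So this extension is a resolution of length~$m$ of the new model.

\begin{proposition}
\label{prop:step}
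Let~$\cT$ be a resolution of length~$m>0$ of a model~$\cD$.
After adjoining finitely many objects to~$\cD$ and extending~$\cT$ accordingly, there are decompositions
\begin{equation*}
\cD=\langle\cD',i_*F\rangle,\qquad\cT=\langle\cT',L',L\rangle,
\end{equation*}
where~$i_*F$, $L'$, and~$L$ are exceptional and~$\cT'$ is a resolution of length~$m-1$ of~$\cD'$.
\end{proposition}

\begin{proof}
Put~$K=K_m$, $L=L_m$, and~$F=\pi(L)$.
Let~$\cK'$ be generated by~$K_1,\dots,K_{m-1}$.
Then~$\cK$ has a semiorthogonal decomposition into~$\cK'$ and the thick subcategory generated by~$K$.

{\bf Step 1.}
The module~$\Ext^\bullet(K,\bS K)\cong\Ext^\bullet(K,K)^\vee$ is free of rank~$1$ over~$\Ext^\bullet(K,K)$, and a generator is a morphism~$K[3]\to\bS K$.
Its cone lies in~$\cK\cap K^\perp=\cK'$.
Therefore
\begin{equation}
\label{eq:duality}
\RHom(K,G)\cong\RHom(G,K)^\vee[-3]\qquad\text{for all~$G\in{}^\perp\cK'$.}
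\end{equation}

{\bf Step 2.}
We define objects~$L^{(r)}\in{}^\perp\cK'$ with~$\RHom(L^{(r)},K)\cong\CC[-2r]$ by
\begin{equation*}
L^{(0)}\coloneqq L,\qquad L^{(r+1)}\coloneqq\Fib(L^{(r)}\to K[2r]).
\end{equation*}
The morphisms~$L^{(r+1)}\to L^{(r)}$ have cones in~$\cK$ and induce zero on~$\Ext^\bullet(-,K)$.
So the functor~$\colim_r\RHom(L^{(r)},-)$ vanishes on~$\cK$, and hence
\begin{equation}
\label{eq:quotient}
\RHom(F,\pi(G))\cong\colim_r\RHom(L^{(r)},G)\qquad\text{for all~$G\in\cT$.}
\end{equation}
The successive cones in this system are~$\RHom(K,G)[1-2r]$, so the colimit is bounded below.
For~$G=L$ we obtain from~\eqref{eq:duality} a triangle
\begin{equation}
\label{eq:end}
\REnd(L)\longrightarrow\REnd(F)\longrightarrow\textstyle\bigoplus_{r\ge1}\CC[-2r].
\end{equation}
In particular, $F$ is nodal.

{\bf Step 3.}
Apply Proposition~\ref{prop:killing}.
Each of its operations lifts to~$L$ and does not change~$\RHom(L,K_j)$.
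We may therefore assume that~$\Ext^\bullet(F,F)=\CC[\theta]$.
Then~$i_*F$ is exceptional and generates an admissible subcategory, and we put~$\cD'\coloneqq(i_*F)^\perp$.

No positive power of~$\theta$ comes from the finite dimensional algebra~$\Ext^\bullet(L,L)$.
So the second map in~\eqref{eq:end} is bijective on cohomology in positive degrees, and~$L$ is exceptional.
Put~$L'\coloneqq L^{(1)}$.
Its definition gives~$\RHom(L,L')=0$, and then~\eqref{eq:duality} gives
\begin{equation*}
\REnd(L')\cong\RHom(K[-1],L')\cong\CC.
\end{equation*}
Thus~$(L',L)$ is an exceptional pair generating the same subcategory as~$K$ and~$L$, just as for the adherent objects of~\cite{KS23}.
Its right orthogonal~$\cT'$ contains~$\cK'$.

{\bf Step 4.}
Since~$\RHom(K,\cT')=0$, any morphism from an object of~$\cK$ to an object of~$\cT'$ factors through~$\cK'$.
Hence~$\cT'/\cK'\to\cT/\cK$ is fully faithful.
Its image lies in~$F^\perp$ by~\eqref{eq:quotient}, and together with~$F$ it generates~$\cD_o^{\coh}$, so it equals~$F^\perp$.
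The complexes~$\RHom(F,G)$ are bounded below, so by~\eqref{eq:push} such a complex vanishes if and only if~$\RHom(i_*F,i_*G)$ does.
This identifies~$F^\perp$ with~$(\cD')_o^{\coh}$ and proves~(R1) for~$\cT'$.

For~(R2) we apply the left adjoint of the inclusion~$\cT'\subset\cT$ to~$L_1,\dots,L_{m-1}$.
The Serre functor of~$\cT'$ is~$\bS$ followed by the right adjoint of the inclusion.
This adjoint is the identity on~$\cK'$ and kills~$\bS K$.
By Step~1 these generate~$\cK$, and~(R3) follows.
\end{proof}

\subsection{Degenerations with two components}

\begin{theorem}
\label{thm:degeneration}
Let~$\cY$ be an orbifold, flat and proper over~$B$ and smooth over~$B\setminus\{o\}$.
Assume that its central fiber is a reduced union of two smooth divisors~$Y_1$ and~$Y_2$ meeting transversally along~$D$.
Assume that~$D$ has a full exceptional collection of sheaves which are restrictions of objects of~$\Db(Y_1)$.
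After shrinking~$B$, there are a smooth and proper category~$\cC$ over~$B$, an $R$-linear functor~$\Pi\colon\Db(\cY)\to\cC$, and objects~$H_1,\dots,H_l\in\cC$ such that\textup:
\begin{enumerate}[label=\textup{(\alph*)}]
\item
for~$b\ne o$ the functor~$\Pi_b$ is fully faithful, the objects~$(H_j)_b$ are exceptional, and in some order they form with the image of~$\Pi_b$ a semiorthogonal decomposition of~$\cC_b$\textup;
\item
$\cC_o$ is obtained from~$\Db(Y_1)\oplus\Db(Y_2)$ by adding and removing exceptional objects.
\end{enumerate}
In particular, $\Db(\cY_b)\approx\Db(Y_1)\oplus\Db(Y_2)$ for~$b\ne o$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:order} the model~$\Db(\cY)$ has a resolution, and this resolution has a common exceptional extension with~$\Db(Y_1)\oplus\Db(Y_2)$.
Apply Proposition~\ref{prop:step} until we reach a model~$\cC$ with a resolution of length zero.
Let~$\Pi$ be the composition of the inclusions and projections that occur, and let~$H_j$ be the images of the adjoined objects.
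The objects that were removed vanish over~$b\ne o$, which proves~(a).

A resolution of length zero is an equivalence, so~$\cC_o^{\coh}$ is smooth and proper.
Then~$\theta$ is nilpotent on each object~$G$.
By~\eqref{eq:theta} this makes~$G$ a summand of an iterated extension of shifts of~$i^*i_*G$.
Hence~$\cC_o=\cC_o^{\coh}$, which proves~(b).
Finally, $\cC$ is smooth over a neighborhood of~$o$ by Lemma~\ref{lem:smooth}.
\end{proof}

\section{Nodes and cusps}
\label{sec:cusps}

Let~$\bE$ be the derived category of an elliptic curve.
Its class for the relation~$\approx$ does not depend on the curve.
Note that~$\approx$ is compatible with direct sums.

\begin{lemma}
\label{lem:easy}
\begin{enumerate}[label=\textup{(\roman*)}]
\item
If~$C$ is a smooth projective curve of genus~$g$, then~$\Db(C)\approx\bE^{\oplus g}$.
\item
If a smooth curve~$C$ lies on a smooth del Pezzo surface~$S$ in a smooth projective threefold~$X$, then~$\Db(\Bl_CX)\approx\Db(X)\oplus\Db(C)$.
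\item
For a nonfactorial degeneration and~$b\ne o$ we have~$\Db(\cX_b)\approx\Db(\widehat X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we apply Theorem~\ref{thm:degeneration}.

(i)
For~$g\le1$ there is nothing to prove.
Otherwise, degenerate a curve of genus~$g$ to curves of genus~$g-1$ and~$1$ meeting at a point, and use induction (cf.~\cite{AK}).

(ii)
In~$X\times\mathbb A^1$ blow up~$S\times\{0\}$ and then the strict transform of~$C\times\mathbb A^1$.
The central fiber consists of~$Y_2=X$ and of the blowup~$Y_1$ of a $\P^1$-bundle over~$S$ along a copy of~$C$.
They meet along~$S$, which has a full exceptional collection of line bundles, and these extend to~$Y_1$ by pullback.
The category~$\Db(Y_1)$ is an exceptional extension of~$\Db(C)$.

(iii)
Make the base change~$t=s^2$ and blow up the point~$p$.
The central fiber consists of~$Y_1=\Bl_p\cX_o$ and a smooth quadric~$Y_2$, meeting along~$D=\P^1\times\P^1$.
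The threefold~$Y_1$ is the blowup of~$\widehat X$ along the exceptional curve, so~$\Db(Y_1)$ is an exceptional extension of~$\Db(\widehat X)$.
The given line bundle and~$\cO_{Y_1}(D)$ restrict to~$\cO(1,0)$ and~$\cO(-1,-1)$.
Hence all line bundles on~$D$ extend to~$Y_1$.
\end{proof}

When~$\rH^{>0}(\cO_{\widehat X})=0$, part~(iii) also follows from~\cite{KS23}.
We now turn to cusps, whose categorical resolutions were studied in~\cite{Fi}.

\begin{proposition}
\label{prop:cusp}
For a cuspidal degeneration and~$b\ne o$ we have
\begin{equation*}
\Db(\cX_b)\approx\Db(\Bl_p\cX_o)\oplus\bE.
\end{equation*}
\end{proposition}

\begin{proof}
In suitable \'etale coordinates at~$p$ we have~$t=q(x,y,z)+w^3$, where~$q=xy+z^2$.
Make the base change~$t=s^6$, and let~$\cY$ be the stacky weighted blowup of~$p$ with weights~$(3,3,3,2,1)$ for~$(x,y,z,w,s)$.
It is defined globally, since the ideals involved are supported at~$p$.
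It is an orbifold, and its central fiber is reduced with two smooth transversal components.
One is the hypersurface
\begin{equation*}
Y_1=\{xy+z^2+w^3=s^6\}\subset\P(3,3,3,2,1)
\end{equation*}
in a weighted projective stack.
The other, $Y_2$, is the weighted blowup of~$\cX_o$.
Their intersection is~$D=Y_1\cap\{s=0\}$.

{\bf The double locus.}
The projection to~$(x:y:z)$ identifies~$D$ with the cube root stack of~$\P^2$ along the conic~$\{q=0\}$.
Let~$\Gamma=D\cap\{w=0\}$ be the $\mu_3$-gerbe over the conic, and let~$\gamma=\Gamma\cap\{x=z=0\}$ be its fiber over one point.
The root stack formula gives a full exceptional collection on~$D$ that consists of twists by line bundles~$\cO(j)$ of the sheaves~$\cO_D$, $\cO_\Gamma$, and~$I_{\gamma/\Gamma}$.
Consider the substacks
\begin{equation*}
\ell=\{x=w=z-s^3=0\}\subset S=\{w=0\}\subset Y_1.
\end{equation*}
The coordinate~$s$ is not a zero divisor on~$\ell$ or on~$S$, and it cuts out~$\gamma$ and~$\Gamma$.
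So the three sheaves are the restrictions of~$\cO_{Y_1}$, $\cO_S$, and~$I_{\ell/S}$.
Theorem~\ref{thm:degeneration} applies, and it remains to describe the two components.

{\bf The first component.}
The sum of the weights exceeds the degree of~$Y_1$ by~$6$.
By Orlov's theorem~\cite{Or}, the category~$\Db(Y_1)$ is an extension by six exceptional objects of the graded singularity category of~$xy+z^2+w^3-s^6$.
By Kn\"orrer periodicity~\cite{Kn} we may drop the term~$xy$.
The remaining weights~$(3,2,1)$ add up to the degree.
So the same theorem identifies this singularity category with the derived category of the elliptic curve~$\{z^2+w^3=s^6\}\subset\P(3,2,1)$.

{\bf The second component.}
Let~$X'$ be the blowup of~$\Bl_p\cX_o$ at the vertex of the exceptional cone, and let~$N\cong\mathbb F_2$ be the strict transform of the cone.
We claim that~$\Bl_\Gamma Y_2$ is the cube root stack of~$X'$ along~$N$.
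Over a neighborhood of~$p$ the stack~$Y_2$ has homogeneous coordinates~$\xi\in\CC^3\setminus\{0\}$, $\omega$, $\eta$ of weights~$3,2,-1$, with
\begin{equation*}
q(\xi)+\omega^3=0,\qquad(x,y,z)=\eta^3\xi,\qquad w=\eta^2\omega.
\end{equation*}
The blowup of~$\Gamma=\{\omega=\eta=0\}$ is given by~$\omega=\rho\omega'$ and~$\eta=\rho\eta'$, so that
\begin{equation*}
q(\xi)+\rho^3\omega'^3=0,\qquad(x,y,z)=\rho^3\eta'^3\xi,\qquad w=\rho^3\eta'^2\omega'.
\end{equation*}
This is the cube root stack along~$\{\sigma=0\}$ of the variety defined by the same formulas with~$\sigma$ in place of~$\rho^3$.
The chart~$\eta'\ne0$ of that variety is the complement of the vertex in~$\Bl_p\cX_o$.
The chart~$\omega'\ne0$ is the blowup of the vertex in the local coordinates~$(x,y,z)/w=\eta'\xi/\omega'$.
This proves the claim.

Both~$\Gamma$ and~$N$ have full exceptional collections.
Hence~$\Db(\Bl_\Gamma Y_2)$ is a common exceptional extension of~$\Db(Y_2)$ and~$\Db(\Bl_p\cX_o)$.
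\end{proof}

Combining Proposition~\ref{prop:ladder} with Proposition~\ref{prop:cusp} and Lemma~\ref{lem:easy}(iii), we obtain the effect of a splitting.

\begin{corollary}
\label{cor:splitting}
In Setup~\textup{\ref{setup}} we have~$\Db(X)\approx\Db(X^{\mathrm s})\oplus\bE^{\oplus(n-1)}$.
\end{corollary}

\section{Fano threefolds}
\label{sec:fano}

\begin{theorem}
\label{thm:fano}
If~$X$ is a smooth Fano threefold and~$C$ is a smooth projective curve of genus~$h^{1,2}(X)$, then~$\Db(X)\approx\Db(C)$.
\end{theorem}

\begin{proof}
Call a smooth projective threefold~$X$ {\sf good} if~$\Db(X)\approx\bE^{\oplus g}$ for some~$g$.
The dimension of~$\HH_1$ is unchanged by exceptional extensions and is constant in smooth and proper families~\cite[Theorem~1.3]{Ma}.
So for a good Fano threefold we have~$g=h^{1,2}(X)$.
By Lemma~\ref{lem:easy}(i) it is enough to find one good member in each family.

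The same lemma provides two basic kinds of good threefolds.
The first are blowups, along smooth curves, of threefolds with a full exceptional collection.
The second are smooth threefolds fibered in quadric surfaces over~$\P^1$.
By~\cite{K08} and Tsen's theorem their derived categories are exceptional extensions of the derived categories of curves.
By Corollary~\ref{cor:splitting} a hypersurface with a good splitting is good.

{\bf Step 1. Double covers.}
Let~$W$ be a smooth projective threefold and let~$A$ be a very ample class such that~$-K_W-A$ is ample.
Put~$V=\P_W(\cO\oplus\cO(A))$, and let~$\alpha=\beta$ be the tautological class, which contracts~$V$ onto the cone over~$W$.
Then~$M$ is the pullback of~$-K_W-A$, and Setup~\ref{setup} holds if~$A^3\ge2$.
A general~$X\in|2\alpha|$ is a double cover of~$W$ branched in~$|2A|$.
Eliminating the fiber coordinate of~$V$ identifies~$X^{\mathrm s}$ with a general divisor in~$|\cO(2)\boxtimes\cO(A)|$ on~$\P^1\times W$.

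For~$(W,A)=(\P^3,\cO(2))$ this divisor is a quadric fibration, so~$\sY_2$ is good.
The families 2-2, 2-6, 2-8, and~3-1 of~\cite{MM} contain the double covers with
\begin{equation*}
W=\P^1\times\P^2,\qquad\mathrm{Fl}(1,2;3),\qquad\Bl_{\mathrm{pt}}\P^3,\qquad(\P^1)^3,
\end{equation*}
where~$A=(1,2)$ in the first case and~$A=-\frac12K_W$ in the others.
Each~$W$ is a $\P^1$-bundle over~$S=\P^2$ or~$S=\P^1\times\P^1$, and~$A$ has degree~$1$ on the fibers.
So~$X^{\mathrm s}$ is the blowup of~$\P^1\times S$ along the zero locus of a general section of a globally generated bundle of rank~$2$.
This locus is a smooth curve, and the four families are good.

{\bf Step 2. Complete intersections.}
For the cubic~$\sY_3$ take~$V=\P^4$, $\alpha=\cO(1)$, and~$\beta=\cO(2)$.
The splitting is a quadric fibration, so~$\sY_3$ is good.

The families~$\sX_3$, $\sX_4$, and~$\sX_5$ contain the complete intersections~$(4)\subset\P^4$, $(2,3)\subset\P^5$, and~$(2,2,2)\subset\P^6$.
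By Step~1, applied to~$(\P^3,\cO(3))$, a splitting of~$\sX_2$ is a divisor of bidegree~$(2,3)$ in~$\P^1\times\P^3$.
We split these threefolds according to the following table.
In each row~$V$ is a general complete intersection of the listed classes, where~$h_i$ and~$H$ are the hyperplane classes of the lines and of the last factor.
\begin{equation*}
\begin{array}{c|l|l|l|l}
 & \text{ambient space} & \text{equations of~$V$} & \alpha & \beta\\
\hline
\sX_2 & \P^1\times\P^3 & \text{none} & h_1+H & h_1+2H\\
 & (\P^1)^2\times\P^3 & h_1+h_2+H & h_1+H & h_2+H\\
\hline
\sX_3 & \P^4 & \text{none} & 2H & 2H\\
 & \P^1\times\P^4 & h_1+2H & H & h_1+H\\
 & (\P^1)^2\times\P^4 & h_2+H,\ h_1+h_2+H & H & h_1+H\\
\hline
\sX_4 & \P^5 & 2H & H & 2H\\
 & \P^1\times\P^5 & 2H,\ h_1+H & H & h_1+H\\
 & (\P^1)^2\times\P^5 & h_1+H,\ h_2+H,\ h_1+h_2+H & H & H\\
\hline
\sX_5 & \P^6 & 2H,\ 2H & H & H\\
 & \P^1\times\P^6 & 2H,\ h_1+H,\ h_1+H & H & H\\
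 & (\P^1)^2\times\P^6 & h_1+H,\ h_1+H,\ h_2+H,\ h_2+H & H & H
\end{array}
\end{equation*}
Each~$V$ is smooth by Bertini's theorem and connected by the Koszul resolution.
Adjunction gives~$M=H$, and~$H^3(\alpha+\beta)$ is the anticanonical degree of the original Fano threefold.
The classes~$\alpha$ and~$\beta$ are birational, because the coordinates on any line they do not involve can be solved for from the equations of~$V$.
So Setup~\ref{setup} holds in every row.

A splitting replaces the equation of class~$\alpha+\beta$ by two equations of classes~$h+\alpha$ and~$h+\beta$, where~$h$ comes from a new line.
Thus, within each block, the splitting in one row is a deformation of the hypersurface in the next row.
The last splitting in each block is cut out in~$(\P^1)^3\times\P^N$ by~$N$ general equations that are linear on~$\P^N$.
They form a general morphism from~$\cO^{\oplus(N+1)}$ to a globally generated bundle of rank~$N$ on~$(\P^1)^3$.
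Its degeneracy locus is a smooth curve, and the threefold is the blowup of~$(\P^1)^3$ along this curve.
Hence~$\sX_2$, $\sX_3$, $\sX_4$, and~$\sX_5$ are good.

{\bf Step 3. The other threefolds of Picard rank one.}
The space~$\P^3$, the quadric, $\sY_5$, and~$\sX_{12}$ have full exceptional collections.
The derived categories of~$\sY_4$, $\sX_7$, $\sX_9$, and~$\sX_{10}$ are exceptional extensions of those of curves.
For both facts see~\cite{K06,K09}.

By~\cite[Lemma~2.5, Proposition~2.6, and Theorem~A.9]{KS25} there is a nonfactorial degeneration with smooth fibers of type~$\sX_{2d+2}$.
Its small resolution~$\widehat X$ is the blowup of a smooth~$\sY_d$ along a smooth rational curve if~$d\ge2$.
If~$d=1$, it is the blowup of any given $1$-nodal~$\sY_1$ at its node.
By Lemma~\ref{lem:easy}(iii) the families~$\sX_6$ and~$\sX_8$ are good, and so is the blowup of a $1$-nodal~$\sY_1$.

To treat a smooth~$\sY_1$, take coordinates~$(x_0,x_1,x_2,y,z)$ on~$\P(1,1,1,2,3)$ and put
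\begin{equation*}
f=z^2+x_0^2y^2+x_0^4x_1^2+f',
\end{equation*}
where~$f'$ is a general sextic vanishing to order at least~$3$ at~$p=(1:0:0:0:0)$.
The linear system spanned by such~$f$ has no base point other than~$p$.
So the only singularity of~$\{f=0\}$ is a cusp at~$p$.
The family~$f+tx_0^6$ is a cuspidal degeneration of~$\sY_1$.
The family~$f+tx_0^4x_2^2$ shows that the blowup of the cusp deforms to the blowup of a $1$-nodal~$\sY_1$.
By Proposition~\ref{prop:cusp} the family~$\sY_1$ is good.

{\bf Step 4. Higher Picard rank.}
We use the classification~\cite{MM}, \cite[Chapter~12]{IP}.
A Fano threefold of Picard rank at least~$2$ is the blowup of a Fano threefold along a smooth curve, or a $\P^1$-bundle over~$\P^2$ or~$\P^1\times\P^1$, or a member of one of the families 2-2, 2-6, 2-8, 2-18, 3-1, 3-2.
The $\P^1$-bundles have full exceptional collections, and four of the six families were treated in Step~1.
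The family~2-18 consists of quadric fibrations.
A member of~3-2 is a divisor in a $\P^2$-bundle over~$\P^1_u\times\P^1_v$ with equation
\begin{equation*}
f_{2,3}\,x_0^2+x_0(f_{1,2}\,x_1+f'_{1,2}\,x_2)+q_v(x_1,x_2)=0,
\end{equation*}
where the indices of~$f$ are bidegrees and~$q_v$ is a quadratic form depending linearly on~$v$.
The substitution~$y_i=u_ix_0$ presents a general member as the blowup of a quadric fibration over~$\P^1_v$ along the smooth rational curve~$\{y_0=y_1=q_v=0\}$.
So these families are good.

The six families have~$h^{1,2}>0$.
By induction on the Picard rank, every Fano threefold with~$h^{1,2}=0$ therefore has a full exceptional collection.
Now let~$X=\Bl_{C'}X'$, where the Fano threefold~$X'$ is good by induction.
If~$C'$ is rational or~$h^{1,2}(X')=0$, then~$X$ is good.
By the tables, this covers all remaining families except 2-1, 2-3, 2-5, and~2-10.
These are the blowups of~$\sY_d$, $1\le d\le4$, along the intersection of two members of~$|-\frac12K|$.
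A general such curve lies on a smooth del Pezzo surface, and Lemma~\ref{lem:easy}(ii) completes the proof.
\end{proof}

\section{Chains of families}
\label{sec:chains}

The chain constructed in~\S\ref{sec:fano} alternates deformations with exceptional extensions.
To prove Theorem~\ref{thm:main} we carry the extensions along the deformations.

Call two objects of a smooth and proper category~$\cA$ {\sf algebraically equivalent} if they are joined by a chain of families of objects over smooth connected curves.
Scaling the connecting morphism shows that the middle term of a triangle is equivalent to the sum of the other two.
Hence the equivalence classes form a group~$\mathrm N(\cA)$, a quotient of~$\mathrm K_0(\cA)$.
It is additive for semiorthogonal decompositions and carries the Euler form.

We say that~$\cA$ is {\sf tame} if~$\mathrm N(\cA)$ is free of rank~$r=\dim\HH_0(\cA)$ and its Euler form is unimodular.
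Tameness is preserved by direct sums and by adding or removing exceptional objects.
A smooth and proper family with two marked fibers is {\sf tame} if both marked fibers are tame and the family contains~$r$ objects whose fiberwise Euler matrix is unimodular.
These objects then give a basis of~$\mathrm N$ in both marked fibers.

\begin{lemma}
\label{lem:tame}
After finite base changes, all families used in the proof of Theorem~\textup{\ref{thm:fano}} are tame.
\end{lemma}

\begin{proof}
Curves are tame.
Let~$X$ be a smooth projective rationally connected threefold such that~$\rH_2(X,\ZZ)$ is torsion free.
Its cycles modulo algebraic equivalence form the group~$\rH^{\mathrm{even}}(X,\ZZ)$.
For $1$-cycles this is proved in~\cite{BSr,Vo}.
Filtering by the codimension of support, we see that~$\mathrm N(\Db(X))$ is generated by lifts of a homogeneous basis of this group.
Their Euler matrix is unimodular by Poincar\'e duality, so~$X$ is tame.

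The smooth threefolds in our chain are rationally connected, and we check that their groups~$\rH_2$ are torsion free.
This holds for Fano threefolds~\cite[Lemma~A.12]{KS25}, and the torsion of~$\rH_2$ is a birational and deformation invariant.
In a nonfactorial degeneration, $\rH_2(\cX_b,\ZZ)$ is the quotient of~$\rH_2(\widehat X,\ZZ)$ by the class of the exceptional curve, and this class generates a direct summand~$\ZZ$.
In a cuspidal degeneration the link of~$p$ is an integral homology sphere, because the skew Milnor lattice of~$\rA_2$ is unimodular.
The Mayer--Vietoris sequence then gives~$\rH_2(\Bl_p\cX_o,\ZZ)\cong\rH_2(\cX_b,\ZZ)\oplus\ZZ$.
So the torsion never changes, and all these threefolds are tame.
Every marked fiber is obtained from a sum of such threefolds and curves by adding and removing exceptional objects, so it is tame too.

Up to a constant direct summand, each family is either~$\Db(\cY)$ for a smooth projective family~$\cY\to B$, or a category~$\cC$ from Theorem~\ref{thm:degeneration}.
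Subvarieties generating the even cohomology of a very general fiber~$\cY_b$ spread out over a finite cover~$B'\to B$ with~$B'$ smooth.
The structure sheaves of their closures are coherent sheaves on~$\cY\times_BB'$.
In the first case suitable sums of their shifts are the required objects.
In the second case we apply~$\Pi$ to them.
The resulting modules over the base change~$\cC_{B'}$ are perfect over~$B'$, hence belong to~$\cC_{B'}$ by smoothness.
Together with the objects~$H_j$ they have unimodular Euler matrix by Theorem~\ref{thm:degeneration}(a).
\end{proof}

\begin{lemma}
\label{lem:transport}
If~$\cA$ and~$\cB$ are joined by a chain of tame families, then any extension of~$\cA$ by~$n$ exceptional objects is joined by such a chain to an extension of~$\cB$ by~$n$ exceptional objects.
\end{lemma}

\begin{proof}
We use induction on~$n$, and we may assume that~$\cA$ and~$\cB$ are the marked fibers of one family~$\cC$.
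Let~$\langle\cA,E_1,\dots,E_n\rangle$ be the extension.
Its subcategory~$\langle\cA,E_1\rangle$ is the gluing along the object~$P\in\cA$ that represents~$\RHom(-,E_1)$.
By tameness~$P$ is algebraically equivalent to the restriction of some~$G\in\cC$.
Glue an exceptional object along the families that realize this equivalence, and then along~$G$.
We obtain a chain of tame families from~$\langle\cA,E_1\rangle$ to an extension~$\langle\cB,E'_1\rangle$.
Now apply the induction hypothesis to this chain.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}} and its corollaries]
Suppose that~$\cB$ is obtained from~$\cA$ by a sequence of tame families and of additions and removals of exceptional objects.
We claim that some exceptional extensions~$\cA^+$ and~$\cB^+$ are joined by a chain of tame families.
Assume this for~$\cB$, and let~$\cB'$ be the next term of the sequence.
If~$\cB$ and~$\cB'$ are joined by a tame family, apply Lemma~\ref{lem:transport} to~$\cB^+$.
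If~$\cB=\langle\cB',E\rangle$, then~$\cB^+$ is already an extension of~$\cB'$.
If~$\cB'=\langle\cB,E\rangle$ is the gluing along~$P\in\cB$, glue~$E$ to~$\cB^+$ along the same object.
This gives a common extension of~$\cB^+$ and~$\cB'$, and Lemma~\ref{lem:transport} carries it back to an extension of~$\cA^+$.
The claim follows.

Theorem~\ref{thm:main} now follows from Theorem~\ref{thm:fano} and Lemma~\ref{lem:tame}.
If~$h^{1,2}(X)=h^{1,2}(X')$, we concatenate the sequences for~$X$ and~$X'$ and apply the claim again.
This proves one implication of Corollary~\ref{cor:classification}, and the invariance of~$\dim\HH_1$ proves the other.
Finally, the relation~$\Db(X)\approx\bE^{\oplus g}$ gives~$\nu(\Db(X))=g\,\nu(\bE)+c\,\nu(\Db(\mathrm{pt}))$ for an integer~$c$ independent of~$\nu$.
Taking~$\nu=\dim\HH_0$ we find~$c=2+2\rho-2g$, which is Corollary~\ref{cor:additive}.
\end{proof}

\appendix

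\section{Resolutions and smoothness}
\label{sec:appendix}

We first construct the resolution used in Theorem~\ref{thm:degeneration}.
It is a variant of the Auslander orders of~\cite{BD}.
Related crepant resolutions appear in~\cite{Cr} for nodal curves and in~\cite{snc} for normal crossing varieties.

\begin{lemma}
\label{lem:order}
Under the assumptions of Theorem~\textup{\ref{thm:degeneration}} the model~$\Db(\cY)$ has a resolution~$\cT$, and~$\cT$ has a common exceptional extension with~$\Db(Y_1)\oplus\Db(Y_2)$.
\end{lemma}

\begin{proof}
Let~$Y$ be the central fiber, and let~$u$ and~$v$ be local equations of~$Y_1$ and~$Y_2$.
Put~$G=\cO_Y\oplus\cO_{Y_1}$ and
\begin{equation*}
\cR\coloneqq\cHom(G,G),\qquad P_0\coloneqq\cHom(G,\cO_Y),\qquad P_1\coloneqq\cHom(G,\cO_{Y_1}),
\end{equation*}
where these sheaves of homomorphisms are underived.
Thus~$P_j=e_j\cR$ for the two idempotents~$e_0,e_1\in\cR$.
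Let~$\cT$ be the bounded derived category of coherent right $\cR$-modules.
The isomorphisms~$\cR/\cR e_0\cR\cong\cO_D$ and~$\cR/\cR e_1\cR\cong\cO_{Y_2}$ define functors~$\kappa\colon\Db(D)\to\cT$ and~$\mu\colon\Db(Y_2)\to\cT$.
Their right adjoints~$\kappa^!$ and~$\mu^!$ are computed by the locally projective resolutions
\begin{gather}
\label{eq:res-kappa}
0\to P_1(-Y)\xrightarrow{\ v\ }P_0(-Y_1)\xrightarrow{\ u\ }P_0\to P_1\to\kappa(\cO_D)\to0,\\
\label{eq:res-mu}
0\to P_1(-Y_2)\xrightarrow{\ v\ }P_0\to\mu(\cO_{Y_2})\to0.
\end{gather}
Exactness is checked after multiplying by~$e_0$ and by~$e_1$, using that~$u$ and~$v$ generate each other's annihilators in~$\cO_Y$.
Note that the line bundle~$\cO(-Y)$ is trivial.

{\bf Step 1.}
The functor~$\lambda\colon\Db(Y_1)\to\cT$, $a\mapsto a\otimes_{\cO_{Y_1}}P_1$, is fully faithful with right adjoint~$N\mapsto Ne_1$.
The image of~$\mu$ generates the kernel of this adjoint.
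By~\eqref{eq:res-mu} the functor~$\mu$ is fully faithful, and the bimodule~$\mu^!(P_1)$ is the shifted sheaf~$\cO_D(Y_2)[-1]$.
Therefore~$\cT=\langle\mu\Db(Y_2),\lambda\Db(Y_1)\rangle$, with gluing bimodule
\begin{equation*}
\RHom(\mu(c),\lambda(a))\cong\RHom_D(c|_D,a(Y_2)|_D)[-1].
\end{equation*}
In particular, $\cT$ is smooth and proper.

Consider the category of triples~$(a,c,d)\in\Db(Y_1)\times\Db(Y_2)\times\Db(D)$ with morphisms~$a(Y_2)|_D\to d$ and~$c|_D\to d$.
It is glued from~$\Db(Y_1)\oplus\Db(Y_2)$ and~$\Db(D)$.
It also has a semiorthogonal decomposition whose three components consist of the objects~$(0,c,0)$, $(0,0,d)$, and~$(a,0,a(Y_2)|_D)$.
The first and third components are glued by the above bimodule, so they generate a copy of~$\cT$.
Mutating the middle component to the right, we see that this category is the required common extension.

{\bf Step 2.}
The functor~$\pi\colon N\mapsto Ne_0$ is a Serre quotient of abelian categories, and its kernel is~$\kappa(\coh D)$.
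By~\cite[Theorem~3.2]{Mi} it induces a Verdier localization~$\cT\to\Db(Y)$ whose kernel~$\cK$ is generated by the image of~$\kappa$.

Let~$d_j=a_j|_D$, $1\le j\le m$, be the full exceptional collection of sheaves on~$D$.
Put~$K_j=\kappa(d_j)$ and~$L_j=\lambda(a_j)$.
By~\eqref{eq:res-kappa} the complex~$\kappa^!K_j$ has just two cohomology sheaves, in degrees~$0$ and~$3$, both isomorphic to~$d_j$.
This gives~(R1).
Adjunction gives~$\RHom(L_i,K_j)\cong\RHom(d_i,d_j)$, which is~(R2).

Applying~$\cHom_\cR(-,P_0)$ to the resolution~\eqref{eq:res-kappa}, we obtain locally the exact complex
\begin{equation*}
0\to v\cO_Y\to\cO_Y\xrightarrow{\ u\ }\cO_Y\xrightarrow{\ v\ }v\cO_Y\to0.
\end{equation*}
So~$\kappa^!(Q\otimes P_0)=0$ for every perfect complex~$Q$ on~$Y$, and for~$K\in\cK$ we have
\begin{equation*}
\RHom(Q,\pi(\bS K))\cong\RHom(Q\otimes P_0,\bS K)\cong\RHom(K,Q\otimes P_0)^\vee=0.
\end{equation*}
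Hence~$\pi(\bS K)=0$, which is~(R3).
\end{proof}

The last lemma is an abstract form of~\cite[Theorem~2.10]{K21}.

\begin{lemma}
\label{lem:smooth}
If~$\cD$ is a model and~$\cD_o$ is smooth, then~$\cD$ is smooth over a neighborhood of~$o$.
\end{lemma}

\begin{proof}
Write~$\cD=\Perf(\Lambda)$ and~$\Lambda^e=\Lambda^{\mathrm{op}}\otimes_R\Lambda$.
We may assume that the diagonal of~$B\times B$ has trivial normal bundle.
The analog of~\eqref{eq:theta} for this divisor is a morphism of $\Lambda^e$-modules~$\vartheta\colon\Lambda\to\Lambda[2]$.
Its fiber is induced from the diagonal module over~$\Lambda^{\mathrm{op}}\otimes_\CC\Lambda$, so it is perfect because~$\cD$ is smooth over~$\CC$.
Hence all the modules~$\Lambda_r\coloneqq\Fib(\vartheta^r)$ are perfect.
Since~$\Lambda$ has bounded cohomology, it is their colimit.

It follows that~$N\coloneqq\RHom_{\Lambda^e}(\Lambda,\Lambda)$ is the limit of a tower whose successive fibers are the shifts by~$0,-2,-4,\dots$ of one perfect complex of $R$-modules.
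So the modules~$\rH^j(N)$ are finitely generated, and~$\vartheta\colon\rH^j(N)\to\rH^{j+2}(N)$ is bijective for~$j\gg0$.
The complex~$N\otimes_RR/t$ computes the Hochschild cohomology of the smooth and proper category~$\cD_o$, so it is bounded.
By Nakayama's lemma, after shrinking~$B$ we have~$\rH^j(N)=0$ for all~$j\gg0$.
Then~$\vartheta^r=0$ for some~$r$, and~$\Lambda$ is a summand of the perfect module~$\Lambda_r$.
\end{proof}

\begin{thebibliography}{ACGH}

\bibitem[AK]{AK} V.~Alexeev and A.~Kuznetsov, \emph{Augmentations, reduced ideal point gluings and compact type degenerations of curves}, arXiv:2509.12429.

\bibitem[ACGH]{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths, and J.~Harris, \emph{Geometry of algebraic curves, Vol.~I}, Springer, 1985.

\bibitem[BP]{BP} A.~Bayer and A.~Perry, \emph{Kuznetsov's Fano threefold conjecture via K3 categories and enhanced group actions}, J.~Reine Angew. Math. 800 (2023).

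\bibitem[BLS]{BLS} D.~Bergh, V.~Lunts, and O.~Schn\"urer, \emph{Geometricity for derived categories of algebraic stacks}, Selecta Math. 22 (2016).

\bibitem[BSch]{BSch} D.~Bergh and O.~Schn\"urer, \emph{Conservative descent for semi-orthogonal decompositions}, Adv. Math. 360 (2020).

\bibitem[BSr]{BSr} S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).

\bibitem[BD]{BD} I.~Burban and Yu.~Drozd, \emph{Tilting on non-commutative rational projective curves}, Math. Ann. 351 (2011).

\bibitem[CG]{CG} H.~Clemens and P.~Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. 95 (1972).

\bibitem[Cr]{Cr} C.~Crossley, \emph{A categorical flop in dimension one}, arXiv:2505.06940.

\bibitem[Fi]{Fi} C.~Fietz, \emph{Categorical resolutions of cuspidal singularities}, arXiv:2411.19380.

\bibitem[GH]{GH} P.~Green and T.~H\"ubsch, \emph{Connecting moduli spaces of Calabi--Yau threefolds}, Comm. Math. Phys. 119 (1988).

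\bibitem[IP]{IP} V.~Iskovskikh and Yu.~Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.

\bibitem[Kn]{Kn} H.~Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. 88 (1987).

\bibitem[K06]{K06} A.~Kuznetsov, \emph{Hyperplane sections and derived categories}, Izv. Math. 70 (2006).

\bibitem[K08]{K08} A.~Kuznetsov, \emph{Derived categories of quadric fibrations and intersections of quadrics}, Adv. Math. 218 (2008).

\bibitem[K09a]{K09} A.~Kuznetsov, \emph{Derived categories of Fano threefolds}, Proc. Steklov Inst. Math. 264 (2009).

\bibitem[K09b]{K09b} A.~Kuznetsov, \emph{Hochschild homology and semiorthogonal decompositions}, arXiv:0904.4330.

\bibitem[K21]{K21} A.~Kuznetsov, \emph{Simultaneous categorical resolutions}, arXiv:2101.06943.

\bibitem[KS23]{KS23} A.~Kuznetsov and E.~Shinder, \emph{Categorical absorptions of singularities and degenerations}, \'Epijournal G\'eom. Alg\'ebrique (2023), special volume in honour of C.~Voisin, Article~12.

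\bibitem[KS25]{KS25} A.~Kuznetsov and E.~Shinder, \emph{Derived categories of Fano threefolds and degenerations}, Invent. Math. 239 (2025).

\bibitem[LS]{LS} V.~Lunts and O.~Schn\"urer, \emph{Smoothness of equivariant derived categories}, Proc. Lond. Math. Soc. 108 (2014).

\bibitem[Ma]{Ma} A.~Mathew, \emph{Kaledin's degeneration theorem and topological Hochschild homology}, Geom. Topol. 24 (2020).

\bibitem[Mi]{Mi} J.~Miyachi, \emph{Localization of triangulated categories and derived categories}, J.~Algebra 141 (1991).

\bibitem[MM]{MM} S.~Mori and S.~Mukai, \emph{Classification of Fano $3$-folds with $B_2\ge2$}, Manuscripta Math. 36 (1981); erratum, 110 (2003).

\bibitem[Or]{Or} D.~Orlov, \emph{Derived categories of coherent sheaves and triangulated categories of singularities}, in: Algebra, arithmetic, and geometry, Vol.~II, Progr. Math. 270, Birkh\"auser, 2009.

\bibitem[SNC]{snc} \emph{A crepant categorical resolution for simple normal crossing varieties}, arXiv:2612.35779.

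\bibitem[Vo]{Vo} C.~Voisin, \emph{On integral Hodge classes on uniruled or Calabi--Yau threefolds}, Adv. Stud. Pure Math. 45 (2006).

\bibitem[ZhQ]{QZ} Q.~Zhang, \emph{Rational connectedness of log $\mathbb Q$-Fano varieties}, J.~Reine Angew. Math. 590 (2006).

\bibitem[ZhS]{SZ} S.~Zhang, \emph{Bridgeland moduli spaces and Kuznetsov's Fano threefold conjecture}, arXiv:2012.12193.

\end{thebibliography}

\end{document}
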